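\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{a4wide}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathop{}\!\mathrm d}
\newcommand{\Rot}{\mathsf J}
\newcommand{\eps}{\varepsilon}
\newcommand{\hex}{h_{\mathrm{ex}}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\title[Stable Ginzburg--Landau vorticities]{Stable Ginzburg--Landau vortices do not concentrate on lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
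\begin{abstract}
We prove that the limiting vorticity of stable solutions of the planar
Ginzburg--Landau equations with applied magnetic field is a bounded
nonnegative function. This answers a question of Sandier and Serfaty in the
mean-field regime. The vorticity equals the induced field where that field
has zero gradient, and it vanishes elsewhere. The same holds for solutions
of bounded Morse index, and no convergence of energies is assumed. The proof
compares the second variations along a vector field and along its rotation by
a right angle, each corrected by a change of phase. The Hodge decomposition
cancels the leading terms, and the remaining ones bound the interaction
between any two separated groups of vortices.
\end{abstract}

\maketitle

\section{Introduction and main result}\label{sec:introduction}

The Ginzburg--Landau functional describes a superconducting cylinder in a
parallel magnetic field. Its unknowns are a complex order parameter $u$ and a
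magnetic potential $A$. Above a critical value of the applied field, the
sample is pierced by vortices, which are zeros of $u$ around which the phase
winds. When there are many vortices, one describes them by a density.

Let $\Omega\subset\R^2$ be a smooth, bounded, simply connected domain. Let
$\eps>0$, and let $\hex=\hex(\eps)$ be the applied field. For
$u\in W^{1,2}(\Omega;\C)$ and $A\in W^{1,2}(\Omega;\R^2)$, put
$\nabla_Au=\nabla u-iAu$ and
\begin{equation}\label{intro:energy}
 G_\eps(u,A)=\int_\Omega\Bigl(\frac12|\nabla_Au|^2
 +\frac{(1-|u|^2)^2}{4\eps^2}+\frac12(\curl A-\hex)^2\Bigr)\dd x .
\end{equation}
We call $h=\curl A$ the \emph{induced field}, $j=\im(\bar u\nabla_Au)$ the
\emph{current}, and $\curl j+h$ the \emph{vorticity}. At a critical point the
vorticity equals $-\Delta h+h$.

The central question is which densities arise from stable critical points as
$\eps\to0$. Minimizers spread their vortices uniformly over a
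two-dimensional region. General critical points can instead arrange them
along curves. Sandier and Serfaty \cite[Chapter~15]{SS07} asked whether
stability forces the limiting vorticity to be more regular; see also
\cite{Rod23}. In this paper we show that it forces the vorticity to be
bounded, and we identify the equation that it satisfies.

\subsection*{Background and earlier results}

A mean-field model for the vortex density was proposed by Chapman, Rubinstein
and Schatzman \cite{CRS96}. For global minimizers, Sandier and Serfaty
\cite{SS00} proved that $h/\hex$ converges to the solution of an obstacle
problem. The functional also has many other stable critical points. Local
minimizers with a prescribed, diverging number of vortices were constructed
in \cite[Chapter~11]{SS07}, \cite{CSe12} and \cite{CJ22}.

Arbitrary critical points were studied in \cite{SS03}, under the assumptions
$G_\eps\leq C\hex^2$ and $\hex\leq C|\log\eps|$, and more generally in
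\cite[Chapter~13]{SS07}. Under these assumptions, a limit $H$ of $h/\hex$ is
stationary for $\int(|\nabla H|^2+H^2)$ with respect to inner variations.
This is a weak form of
\begin{equation}\label{intro:stationary}
 \mu\,\nabla H=0,\qquad\mu=-\Delta H+H .
\end{equation}
It allows $\mu$ to be carried by curves, across which $\nabla H$ changes sign.
Aydi \cite{Ayd08} constructed solutions whose vortices do concentrate on
lines. Such interfaces were studied by Le \cite{Le09}, and Rodiac
\cite{Rod19} described the curves that can carry the singular part of $\mu$.
When $\mu$ is bounded, \eqref{intro:stationary} is the free boundary problem
studied by Caffarelli, Salazar and Shahgholian \cite{CS02,CSS04}.

Less is known about the effect of stability. For a bounded number of vortices
and no magnetic field, Serfaty \cite{Ser05} showed that stability passes to
the renormalized energy. She deduced that the Neumann problem has no stable
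vortex solutions with energy $O(|\log\eps|)$ when $\eps$ is small. The
closest earlier work on a diverging number of vortices is that of Rodiac
\cite{Rod23}. For $\hex$ of order $|\log\eps|$, and assuming convergence of
the energies, he passed to the limit in the second inner variation. The
resulting condition does not exclude lines. He showed that a vorticity carried
by a segment in a small square satisfies it. Using a theorem of Iwaniec and
Onninen \cite{IO22}, he also showed that without magnetic field it holds for
every stationary measure in $H^{-1}$.

A similar obstacle was overcome by Deangelis \cite{Dea26} in his solution of
the Mumford--Shah conjecture. To exclude an isolated piece of the
discontinuity set, he translates it in two perpendicular directions, optimizes
over an outer variation, and adds the two second variations. The Hodge
decomposition shows that the gain from the outer variations cancels the cost
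of the inner ones. Our proof is built on this idea, which can be viewed as a
variational form of Earnshaw's principle in electrostatics.

Density bounds are also known for local minimizers of repulsive interaction
energies \cite{BCLR13,CDM16}. Those results use competitors which split mass.
Here only the sign of the second derivative of $G_\eps$ is available.

\subsection*{Main result}

Let $(u,A)$ be a critical point of $G_\eps$, and let $U\subset\Omega$ be open.
The \emph{index} of $(u,A)$ in $U$ is the supremum of the dimensions of the
subspaces of $C_c^\infty(U;\C\times\R^2)$ on which the second derivative of
$G_\eps$ at $(u,A)$ is negative definite. We call $(u,A)$ \emph{stable} in $U$
if this index is zero. Only compactly supported variations are used, so the
index in $\Omega$ is at most the usual Morse index.

We consider critical points $(u_\eps,A_\eps)$, along a sequence $\eps\to0$,
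such that
\begin{equation}\label{intro:regime}
 \hex\geq1,\qquad \eps\hex^2\to0,\qquad
 G_\eps(u_\eps,A_\eps)\leq\Lambda\hex^2
\end{equation}
for some constant $\Lambda$. The energy bound is the one used in
\cite{SS03,Rod23}. It holds for every configuration with less energy than
$(1,0)$. Under \eqref{intro:regime}, the functions
$H_\eps=\curl A_\eps/\hex$ are bounded in $W^{1,2}(\Omega)$. If $H$ is a weak
limit of a subsequence, the vorticities divided by $\hex$ converge weakly in
$H^{-1}(\Omega)$ to the \emph{limiting vorticity} $\mu=-\Delta H+H$.

\begin{theorem}[Stable limiting vorticities]\label{main:magnetic}
Let $(u_\eps,A_\eps)$ be critical points of \eqref{intro:energy} satisfying
\eqref{intro:regime}. Suppose that they are stable in $\Omega$ or, more
generally, that their indices in $\Omega$ are bounded. Then every weak limit
$H$ of $H_\eps$ belongs to $W^{2,p}_\loc(\Omega)$ for all $p<\infty$ and
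satisfies $0<H\leq1$. The limiting vorticity is the function
\begin{equation}\label{intro:conclusion}
 \mu=H\,\mathbf 1_{\{\nabla H=0\}} .
\end{equation}
In particular $\mu$ has no singular part, and $0\leq\mu\leq1$.
\end{theorem}

Thus the index tends to infinity along any sequence satisfying
\eqref{intro:regime} whose limiting vorticity charges a curve. Moreover, the
theory of \cite{CS02,CSS04} applies to all stable limits. For instance, when
$\Omega$ is convex, the result of \cite{CS02} shows that the vortices fill at
most one patch, which is convex.

Without magnetic field the conclusion is stronger. Put
\[
 E_\eps(u)=\int_\Omega\Bigl(\frac12|\nabla u|^2
 +\frac{(1-|u|^2)^2}{4\eps^2}\Bigr)\dd x,
\]
and define the index by means of $C_c^\infty(\Omega;\C)$. No boundary
condition is imposed in the next statement.

\begin{theorem}[No magnetic field]\label{main:nonmagnetic}
Let $u_\eps$ solve $-\Delta u_\eps=\eps^{-2}u_\eps(1-|u_\eps|^2)$ in $\Omega$,
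with $|u_\eps|\leq1$ and bounded index. Suppose that
$E_\eps(u_\eps)\leq\Lambda N_\eps^2$, where $N_\eps\geq1$ and
$\eps N_\eps^2\to0$. Then
\[
 N_\eps^{-1}\curl\im(\bar u_\eps\nabla u_\eps)\rightharpoonup0
 \qquad\text{in }H^{-1}(\Omega).
\]
\end{theorem}

Both theorems concern the averaged vorticity, not individual zeros. We do not
treat energies much larger than $\hex^2$, which occur for stable solutions
when $\hex\ll|\log\eps|$, nor fields of order $\eps^{-1/2}$ or larger.

\subsection*{Outline of the proof}

We first localize to a disc $D$ in which the solutions are stable. There we
deform $(u_\eps,A_\eps)$ by $\operatorname{Id}+tX$ and at the same time modify
the potential. By gauge invariance, this modification includes an arbitrary
change of phase. Up to an error controlled by the energy of the vortex cores,
the second variation depends on the solution only through $H_\eps$. The
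Pohozaev identity shows that this error is negligible.

The cost of the deformation contains
$\int|\dbar X|^2|\nabla H_\eps|^2$, which is not weakly continuous. We
therefore optimize over the phase before passing to the limit. The Hodge
decomposition removes this term exactly and leaves
\[
 \mathcal P(X)+\re\mathcal C(X)\geq0 .
\]
Here $\mathcal P$ is Hermitian and $\mathcal C$ is a complex quadratic form.
Passing from $X$ to the perpendicular field $iX$ preserves $\mathcal P$ and
reverses the sign of $\mathcal C$. Consequently $|\mathcal C|\leq\mathcal P$.

In \cite{Dea26} the corresponding sum of second variations is zero, and
equality is forced. In our setting it is not zero, but it is of low order:
apart from a smoothing term due to $\partial D$,
\[
 \mathcal P(X)=\tfrac12\langle\mu,H|X|^2\rangle .
\]
On the other hand, if $X$ and $Y$ have disjoint supports, then
\[
 \mathcal C(X,Y)=-\frac1{2\pi}
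 \Bigl\langle\mu\otimes\mu,\frac{X(z)Y(\zeta)}{(z-\zeta)^2}\Bigr\rangle .
\]
Comparing the two expressions bounds the product of the vorticities of two
small discs at distance $d$ by a multiple of $d^4$. There is no need for the
discs to be isolated from the remaining vortices. Summing over all scales
gives $|\mu|\leq C|H|$. Finally, rapidly oscillating fields $X$ show that
$(\partial H_\eps)^2$ converges weakly to $(\partial H)^2$. This yields
\eqref{intro:stationary}, and hence \eqref{intro:conclusion}.

Section~\ref{sec:reduction} collects the standard facts that we use and
estimates the core energy. Section~\ref{sec:core} contains the
second-variation argument and the proofs of the two theorems.

\section{Reduction to stable discs and to the induced field}\label{sec:reduction}

We write $\Rot(x_1,x_2)=(-x_2,x_1)$. For a critical point $(u,A)$ put
\[
 \rho=|u|,\qquad s=1-\rho^2,\qquad W=\frac{s^2}{4\eps^2}.
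\]
We use the following standard facts; see \cite[Chapter~3]{SS07}. In a suitable
gauge $(u,A)$ is smooth, $\rho\leq1$, and
\begin{equation}\label{red:equations}
 -\nabla_A^2u=\eps^{-2}su,\qquad j=-\Rot\nabla h\quad\text{in }\Omega,
 \qquad h=\hex\quad\text{on }\partial\Omega .
\end{equation}
Since $|j|\leq|\nabla_Au|$, it follows that
$\|h-\hex\|_{W^{1,2}}^2\leq2G_\eps(u,A)$. Under \eqref{intro:regime},
elliptic estimates in the Coulomb gauge on discs of radius $\eps$ give
\begin{equation}\label{red:gradient}
 |\nabla_Au_\eps|\leq C_K/\eps\qquad\text{on each compact }K\subset\Omega .
\end{equation}
Where $u\neq0$, the vector $\rho^{-1}\bar u\nabla_Au$ has real part
$\nabla\rho$ and imaginary part $j/\rho$. On $\{u=0\}$ we have $\nabla_Au=0$
almost everywhere, and we set $j/\rho=0$ there. The stress-energy tensor
\begin{equation}\label{red:stress}
 T=\nabla\rho\otimes\nabla\rho+\frac j\rho\otimes\frac j\rho
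 -\Bigl(\frac12|\nabla_Au|^2+W-\frac12h^2\Bigr)I
\end{equation}
is divergence-free.

We also use the fact that points have zero capacity. It implies that a
distribution in $H^{-1}_\loc$ supported in a locally finite set vanishes, and
that a measure in $H^{-1}_\loc$ has no atoms.

From now on we fix a sequence satisfying \eqref{intro:regime} such that
$H_\eps\rightharpoonup H$ in $W^{1,2}(\Omega)$. We pass to subsequences
without changing notation. Call a disc $D\Subset\Omega$ a \emph{stable disc}
if $(u_\eps,A_\eps)$ is stable in $D$ for all small $\eps$.

\begin{lemma}\label{red:index}
Suppose that the indices are at most $k$. Along a subsequence, all but at most
$k$ points of $\Omega$ lie in a stable disc.
\end{lemma}

\begin{proof}
By a diagonal argument, we may assume that in each disc with rational center
and radius the solutions are either eventually stable or eventually unstable.
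If $k+1$ points lay in no stable disc, we would find $k+1$ disjoint discs of
the second kind. Variations with disjoint supports are orthogonal for the
second derivative, so the index would eventually exceed $k$.
\end{proof}

Define the \emph{core energy density}
\begin{equation}\label{red:core}
 e_\eps=|\nabla\rho|^2+s\,|j/\rho|^2+W=|\nabla_Au|^2-|j|^2+W .
\end{equation}
The next lemma does not use stability. Its proof combines ball growth with
the Pohozaev identity, as in \cite[Chapter~5]{SS07}.

\begin{lemma}\label{red:negligible}
For every compact $K\subset\Omega$, we have $\int_Ke_\eps=o(\hex^2)$.
\end{lemma}

\begin{proof}
Fix $0<\delta\leq\frac12$. By \eqref{red:equations},
\[
 -\tfrac12\Delta s+\eps^{-2}\rho^2s=|\nabla_Au|^2 .
\]
Multiply by $\eta^2\min(s,\delta)$, where $\eta\in C_c^\infty(\Omega)$ equals
one on $K$. Using $|\nabla s|\leq2|\nabla_Au|$ and $\hex\geq1$, we obtain
\[
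 \int_{K\cap\{s<\delta\}}\Bigl(\frac12|\nabla s|^2
 +\frac{\rho^2s^2}{\eps^2}\Bigr)\leq C\delta\hex^2 .
\]
On $\{s<\delta\}$ we have $\rho^2\geq\frac12$ and
$s|j/\rho|^2\leq\delta|\nabla_Au|^2$. Hence
\begin{equation}\label{red:good}
 \int_{K\cap\{s<\delta\}}e_\eps\leq C\delta\hex^2,
\end{equation}
with $C$ independent of $\delta$.

Let $K_\eps=K\cap\{s\geq\delta\}$, which we may assume nonempty. By
\eqref{red:gradient}, $e_\eps\leq C\delta^{-2}W$ on $K_\eps$. In view of
\eqref{red:good}, it suffices to prove that $\int_{K_\eps}W=o(\hex^2)$ for
fixed $\delta$.

Again by \eqref{red:gradient}, the disc of radius $c\delta\eps$ about a point
of $K_\eps$ contributes at least $c\delta^4$ to $\int W$. A maximal disjoint
family of such discs therefore has at most $C\delta^{-4}\hex^2$ members.
Doubling the radii and merging, we cover $K_\eps$ by finitely many disjoint
closed discs whose radii have sum
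\[
 r_\eps\leq C\delta^{-3}\eps\hex^2\to0 .
\]
The ball-growth construction \cite[Chapter~4]{SS07} provides, for $t\geq0$,
families $\mathcal B_t$ of disjoint closed discs starting from this one. Their
unions $U_t$ increase, and their radii have sum $e^tr_\eps$. Between finitely
many merging times, each disc is dilated about its center by the factor
$e^t$. We stop at $t_\eps=\frac12\log(1/r_\eps)$. All the discs then lie in
$\Omega$ for small $\eps$.

The trace of $T$ is $h^2-2W$. On a disc $B$ of radius $r(B)$, the equation
$\dv T=0$ therefore gives
\[
 \int_B(2W-h^2)=-r(B)\int_{\partial B}\nu\cdot T\nu
 \leq r(B)\int_{\partial B}\Bigl(\frac12|\nabla_Au|^2+W\Bigr).
\]
Sum over $B\in\mathcal B_t$ and integrate over $0<t<t_\eps$. The circles sweep
out disjoint annuli, with radial speed $r(B)$. Hence
\[
 2\int_{K_\eps}W\leq\int_{U_{t_\eps}}h^2+\frac{\Lambda\hex^2}{t_\eps}.
\]
The area of $U_{t_\eps}$ tends to zero and $H_\eps$ is bounded in $L^4$.
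Since $t_\eps\to\infty$, the right-hand side is $o(\hex^2)$.
\end{proof}

Substituting $j=-\Rot\nabla h$ in \eqref{red:stress} gives
\[
 -T=\nabla h\otimes\nabla h-\tfrac12(|\nabla h|^2+h^2)I+O(e_\eps).
\]
Lemma~\ref{red:negligible} thus implies
\begin{equation}\label{red:first}
 \dv\Bigl(\nabla H_\eps\otimes\nabla H_\eps
 -\tfrac12\bigl(|\nabla H_\eps|^2+H_\eps^2\bigr)I\Bigr)\to0
 \qquad\text{in }\mathcal D'(\Omega).
\end{equation}

\section{Perpendicular deformations and bounded vorticity}\label{sec:core}

We first prove a local statement in stable discs, and then deduce the two
theorems from it.

\subsection{Deformations with a correction of the potential}

We identify real vectors with complex numbers, so that $\Rot$ is
multiplication by $i$. With $\partial=\frac12(\partial_1-i\partial_2)$ and
$\dbar=\frac12(\partial_1+i\partial_2)$, a real function $g$ has gradient
$2\dbar g$. For a vector field $X$ we write
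\[
 a=\partial X,\qquad b=\dbar X .
\]
Then $DX\,v=av+b\bar v$ and $\det DX=|a|^2-|b|^2$. The pairing
$\langle\mu,\cdot\rangle$ is extended complex-linearly.

\begin{proposition}[Bounded vorticity in stable discs]\label{core:local}
Let $D$ be a stable disc. Then $\mu\in L^\infty_\loc(D)$ and $\mu\nabla H=0$
almost everywhere in $D$.
\end{proposition}

For a real $g\in W^{1,2}(D)$ and vector fields $X$, $B$, define
\begin{equation}\label{core:london}
\begin{aligned}
 L_g(X,B)=\int_D\Bigl(&|B+4ib\,\partial g|^2-8|b|^2|\partial g|^2
 -8\re\bigl(ab(\partial g)^2\bigr)\\
 &+(\curl B-g\dv X)^2-g^2\det DX\Bigr)\dd x .
\end{aligned}
\end{equation}

\begin{lemma}[Second variation in terms of the field]\label{core:second}
Let $(u,A)$ be a critical point which is stable in $D$. For all
$X,B\in C_c^\infty(D;\R^2)$,
\begin{equation}\label{core:secondbound}
 L_h(X,B)\geq-C\int_D|DX|^2e_\eps,
\end{equation}
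where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $\Phi_t=\operatorname{Id}+tX$. Regarding potentials as one-forms, define
$(u_t,A_t)$ for small $|t|$ by
\[
 u_t\circ\Phi_t=u,\qquad\Phi_t^*A_t=A+tB .
\]
This smooth family agrees with $(u,A)$ outside a compact subset of $D$. By
criticality and stability, the coefficient of $t^2$ in $2G_\eps(u_t,A_t)$ is
nonnegative. We compute it by changing variables.

For a real vector $v$,
\begin{align*}
 |D\Phi_t^{-T}v|^2\det D\Phi_t
 &=\frac{|(1+ta)v-tb\bar v|^2}{|1+ta|^2-t^2|b|^2}\\
 &=|v|^2-2t\re(b\bar v^2)+t^2q(v)+O(t^3|v|^2),
\end{align*}
where
\[
 q(v)=2|b|^2|v|^2+2\re(ab\bar v^2).
\]
The term $|\nabla_{A_t}u_t|^2$ is transformed into the sum of these
expressions for $v=\nabla\rho$ and for $v=j/\rho-t\rho B$. Its contribution to
the coefficient of $t^2$ is the integral of
\[
 q(\nabla\rho)+q(j/\rho)+\rho^2|B|^2+4(b\bar j)\cdot B .
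\]
The potential term contributes $2W\det DX$.

The integral of $\curl A_t$ does not depend on $t$, and
\[
 (\curl A_t)\circ\Phi_t=\frac{h+t\curl B}{1+t\dv X+t^2\det DX}.
\]
So the magnetic term contributes $(\curl B-h\dv X)^2-h^2\det DX$.

Now $\rho^2|B|^2\leq|B|^2$ and $q(j/\rho)-q(j)=s\,q(j/\rho)$. By
\eqref{red:core},
\[
 |q(\nabla\rho)|+|q(j/\rho)-q(j)|+2W|\det DX|\leq C|DX|^2e_\eps .
\]
Finally, $\bar j=2i\,\partial h$ by \eqref{red:equations}. Therefore
\[
 q(j)+|B|^2+4(b\bar j)\cdot B
 =|B+4ib\,\partial h|^2-8|b|^2|\partial h|^2
 -8\re\bigl(ab(\partial h)^2\bigr),
\]
which proves \eqref{core:secondbound}.
\end{proof}

The form $L_g(X,B)$ is homogeneous of degree two in $(g,B)$, and the
right-hand side of \eqref{core:secondbound} does not involve $B$. By
Lemma~\ref{red:negligible} and density, in a stable disc we obtain
\begin{equation}\label{core:normalized}
 \liminf_{\eps\to0}\ \inf_{\psi\in W^{1,2}_0(D)}
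 L_{H_\eps}(X,\nabla\psi+iHX)\geq0
 \qquad\bigl(X\in C_c^\infty(D;\C)\bigr).
\end{equation}
Note that the correction $iHX$ is built from the limit $H$, whereas the phase
$\psi$ may depend on $\eps$.

\subsection{Two perpendicular fields and the Hodge decomposition}

Let $n\in L^2(\C;\C)$ have compact support in $D$. Let $F$ be its Cauchy
transform, so that $\dbar F=n$ and $F(z)=O(1/|z|)$ at infinity. The Beurling
transform
\[
 Sn(z)=\partial F(z)=-\frac1\pi\,\mathrm{p.v.}\!\int
 \frac{n(\zeta)}{(z-\zeta)^2}\dd\zeta
\]
is an isometry of $L^2$; see \cite[Chapter~4]{AIM09}. Here and below,
$\dd\zeta$ is area measure. The Hodge decomposition of $in$ is
\[
 in=\tfrac12\,i\nabla\re F-\tfrac12\nabla\im F .
\]
The first summand is orthogonal to all gradients. Hence, for
$\psi\in W^{1,2}_0(D)$ extended by zero,
\[
 \|\nabla\psi+in\|_2^2=\tfrac14\|\nabla\re F\|_2^2
 +\bigl\|\nabla\bigl(\psi-\tfrac12\im F\bigr)\bigr\|_2^2 .
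\]
Since $\nabla\re F=n+\overline{Sn}$, the first term equals
$\frac12\|n\|_2^2+\frac12\re\int n\,Sn$. The second is smallest when
$\psi-\frac12\im F$ is harmonic in $D$. This function is also harmonic outside
$D$, including at infinity. By reflection in $\partial D$, it then has the
same Dirichlet energy on both sides. Outside $D$ we have
$|\nabla\im F|=|Sn|$. Consequently
\begin{equation}\label{core:hodge}
 \min_{\psi\in W^{1,2}_0(D)}\|\nabla\psi+in\|_2^2
 =\frac12\|n\|_2^2+\frac12\re\int n\,Sn
 +\frac12\int_{\C\setminus D}|Sn|^2 .
\end{equation}

Put $\gamma=\partial H$ and $\theta_\eps=\mathbf 1_D\,\partial(H_\eps-H)$, so
that $\theta_\eps\rightharpoonup0$ in $L^2$. Along a subsequence there are
finite complex measures $\kappa$ and $\kappa'$ on $D$ such that
\[
 \theta_\eps^2\overset*\rightharpoonup\kappa,\qquad
 \theta_\eps\,S\theta_\eps\overset*\rightharpoonup\kappa' .
\]
For $X\in C_c^\infty(D;\C)$ define
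\begin{align}
 n_X&=HX+4\gamma\,\dbar X,\qquad
 \beta(X)=\frac12\int_{\C\setminus D}|Sn_X|^2,\notag\\
 \mathcal P(X)&=\frac12\langle\mu,H|X|^2\rangle+\beta(X),
 \label{core:hermitian}\\
 \mathcal C_0(X)&=\int\Bigl(\frac12n_X\,Sn_X-8ab\gamma^2
 +2X^2\gamma^2\Bigr),\notag\\
 \mathcal C(X)&=\mathcal C_0(X)+8\int b^2\dd\kappa'-8\int ab\dd\kappa .
 \label{core:complex}
\end{align}
The form $\mathcal P$ is Hermitian. The form $\mathcal C$ is complex
quadratic, and we write $\mathcal C(X,Y)$ for the associated symmetric
bilinear form.

\begin{lemma}\label{core:domination}
Let $D$ be a stable disc. Then $\mathcal P\geq0$, and for all
$X,Y\in C_c^\infty(D;\C)$,
\begin{equation}\label{core:schwarz}
 |\mathcal C(X,Y)|\leq\mathcal P(X)^{1/2}\,\mathcal P(Y)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Take $B=\nabla\psi+iHX$ and $g=H_\eps$ in \eqref{core:london}. Then
\[
 B+4ib\,\partial H_\eps=\nabla\psi+in_\eps,\qquad
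 n_\eps=HX+4b\,\partial H_\eps=n_X+4b\theta_\eps .
\]
We minimize over $\psi$ by \eqref{core:hodge} and pass to the limit term by
term.

The terms containing $|\partial H_\eps|^2$ cancel:
\[
 \tfrac12|n_\eps|^2-8|b|^2|\partial H_\eps|^2
 =\tfrac12H^2|X|^2+4H\re(\bar Xb\,\partial H_\eps).
\]
The integral of the right-hand side is weakly continuous in $H_\eps$. Next,
$\curl(iHX)=\dv(HX)$, so
\[
 \curl B-H_\eps\dv X=X\cdot\nabla H+(H-H_\eps)\dv X
 \to2\re(X\gamma)\qquad\text{in }L^2 .
\]
The square of this limit is $2|X|^2|\gamma|^2+2\re(X^2\gamma^2)$. Also,
$\int ab(\partial H_\eps)^2\to\int ab\gamma^2+\int ab\dd\kappa$.

The kernel of $S$ is smooth and square integrable on
$(\C\setminus D)\times\supp X$. Hence the last term of \eqref{core:hodge}
tends to $\beta(X)$. The commutator $[S,b]$ has a kernel bounded by
$C/|z-\zeta|$, so it is compact on $L^2(D)$. Therefore
\[
 \int n_\eps\,Sn_\eps\to\int n_X\,Sn_X+16\int b^2\dd\kappa' .
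\]
Altogether, the limit in \eqref{core:normalized} exists and equals
\begin{equation}\label{core:limit}
 \re\mathcal C(X)+\beta(X)+\int\Bigl(\frac12H^2|X|^2+2|X|^2|\gamma|^2
 +4H\re(\bar Xb\gamma)-H^2\det DX\Bigr).
\end{equation}

To simplify the integral, use
$\det DX=\dbar(\bar X\partial X)-\partial(\bar X\dbar X)$. Integration by
parts gives
\[
 -\int H^2\det DX=2\int H\re(\gamma X\bar a-\gamma\bar Xb).
\]
Since $\dbar|X|^2=X\bar a+\bar Xb$, the last two terms in \eqref{core:limit}
together contribute
\[
 2\int H\re\bigl(\gamma\,\dbar|X|^2\bigr)
 =\frac12\int H\,\nabla H\cdot\nabla|X|^2 .
\]
The integral in \eqref{core:limit} is thus
\[
 \frac12\int\Bigl(H^2|X|^2+\nabla H\cdot\nabla\bigl(H|X|^2\bigr)\Big)
 =\frac12\langle\mu,H|X|^2\rangle .
\]
We have proved that $\mathcal P(X)+\re\mathcal C(X)\geq0$.

Replacing $X$ by $iX$ gives $\mathcal P(X)-\re\mathcal C(X)\geq0$. Applying
both inequalities to all rotations $e^{i\vartheta}X$, we obtain
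$|\mathcal C(X)|\leq\mathcal P(X)$. By polarization and the parallelogram law,
\[
 4|\mathcal C(X,Y)|\leq\mathcal P(X+Y)+\mathcal P(X-Y)
 =2\mathcal P(X)+2\mathcal P(Y).
\]
Replace $(X,Y)$ by $(tX,Y/t)$ and optimize over $t>0$ to get
\eqref{core:schwarz}.
\end{proof}

\subsection{Interaction of separated groups of vortices}

\begin{proof}[Proof of Proposition~\ref{core:local}]
If $f$ is holomorphic near $\supp X$, then
\[
 \int n_Xf=\int\bigl(HXf+4\,\partial H\,\dbar(Xf)\bigr)
 =\langle\mu,Xf\rangle .
\]
In particular,
\begin{equation}\label{core:exterior}
 Sn_X(z)=-\frac1\pi\bigl\langle\mu,X\,(z-\cdot)^{-2}\bigr\rangle
 \qquad(z\notin\supp X).
\end{equation}
If $X$ and $Y$ have disjoint supports, all local terms drop out of
$\mathcal C(X,Y)$, including those with $\kappa$ and $\kappa'$. Thus
\begin{equation}\label{core:offdiagonal}
 \mathcal C(X,Y)=\frac12\int n_Y\,Sn_X
 =-\frac1{2\pi}\Bigl\langle\mu\otimes\mu,
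 \frac{X(z)Y(\zeta)}{(z-\zeta)^2}\Bigr\rangle .
\end{equation}

\subsubsection*{The product $H\mu$ is a positive measure}
Define a distribution on $D$ by
$\langle\sigma,\varphi\rangle=\langle\mu,H\varphi\rangle$. Fix $X$, and put
$X_\xi(x)=e^{i\xi\cdot x}X(x)$ for $\xi\in\R^2$. By \eqref{core:exterior} and
the Fourier description of the $H^{-1}$ norm,
\[
 \int_{\R^2}\frac{\beta(X_\xi)}{1+|\xi|^2}\dd\xi
 =C\int_{\C\setminus D}\bigl\|X(z-\cdot)^{-2}\mu\bigr\|_{H^{-1}}^2\dd z
 <\infty .
\]
The weight $(1+|\xi|^2)^{-1}$ is not integrable, so
$\inf_\xi\beta(X_\xi)=0$. Since $\mathcal P(X_\xi)\geq0$ and $|X_\xi|=|X|$, we
conclude that $\langle\sigma,|X|^2\rangle\geq0$.

Given $0\leq\varphi\in C_c^\infty(D)$, take $X=\chi\sqrt{\varphi+t}$, where
$\chi$ is a cutoff equal to one on $\supp\varphi$, and let $t\downarrow0$.
This gives $\langle\sigma,\varphi\rangle\geq0$. Hence $\sigma$ is a
nonnegative Radon measure. We write $\|X\|_\sigma$ for the norm in
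$L^2(\sigma)$.

\subsubsection*{An estimate for pairs of discs}
For an open set $O\subset D$, let $\alpha(O)\in[0,\infty]$ be the least
constant such that
\[
 |\langle\mu,X\rangle|\leq\alpha(O)\|X\|_\sigma
 \qquad\text{for all }X\in C_c^\infty(O;\C).
\]
We put $\alpha(O)=\infty$ if no finite constant exists. Fix a compact set
$K\subset D$. We claim that there are $d_K>0$ and $C_K>0$ with the following
property. If $p,p'\in K$ and $0<d=|p-p'|\leq d_K$, then the discs
$O=B_{d/20}(p)$ and $O'=B_{d/20}(p')$ satisfy
\begin{equation}\label{core:pairs}
 \min\{\alpha(O),C_K^{-1}\}\,\min\{\alpha(O'),C_K^{-1}\}\leq16\pi d^2 .
\end{equation}

Take $d_K=\operatorname{dist}(K,\partial D)$. For $X\in C_c^\infty(O;\C)$ let
\[
 N(X)=\sup\bigl\{|\langle\mu,Xf\rangle|:
 f\text{ holomorphic in }O,\ |f|\leq1\bigr\}.
\]
This is finite by Cauchy's estimates. Define $N(Y)$ in the same way for
$Y\in C_c^\infty(O';\C)$. By \eqref{core:exterior},
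$\beta(X)\leq C_K^2N(X)^2$ for a constant $C_K$ independent of $p$ and $d$.

Choose $f$ in the definition of $N(X)$ such that $\tilde X=Xf$ satisfies
$|\langle\mu,\tilde X\rangle|\geq\frac9{10}N(X)$. Then
$N(\tilde X)\leq N(X)$ and $\|\tilde X\|_\sigma\leq\|X\|_\sigma$, so
\[
 \mathcal P(\tilde X)^{1/2}\leq\|X\|_\sigma+C_KN(X).
\]
Choose $\tilde Y$ likewise. On $O\times O'$ we have the expansion
\[
 \frac{(p-p')^2}{(z-\zeta)^2}=\sum_{k,l\geq0}c_{kl}
 \Bigl(\frac{z-p}{d/20}\Bigr)^k\Bigl(\frac{\zeta-p'}{d/20}\Bigr)^l,
 \qquad c_{00}=1,\quad\sum_{k,l}|c_{kl}|=\frac{100}{81}.
\]
Each monomial is holomorphic and bounded by one. Inserting the series in
\eqref{core:offdiagonal}, we find
\[
 |\mathcal C(\tilde X,\tilde Y)|
 \geq\frac1{2\pi d^2}\Bigl(\frac{81}{100}-\frac{19}{81}\Bigr)N(X)N(Y)
 \geq\frac{N(X)N(Y)}{4\pi d^2}.
\]
By \eqref{core:schwarz},
\[
 N(X)N(Y)\leq4\pi d^2\bigl(\|X\|_\sigma+C_KN(X)\bigr)
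 \bigl(\|Y\|_\sigma+C_KN(Y)\bigr).
\]
When $\langle\mu,X\rangle\neq0$, the inequality
$N(X)\geq|\langle\mu,X\rangle|$ gives
\[
 \frac{N(X)}{\|X\|_\sigma+C_KN(X)}
 \geq\frac12\min\Bigl\{\frac{|\langle\mu,X\rangle|}{\|X\|_\sigma},
 C_K^{-1}\Bigr\}.
\]
Taking the supremum over $X$ and $Y$ proves \eqref{core:pairs}.

\subsubsection*{The density bound}
Let $Z$ be the set of points of $D$ all of whose open neighborhoods $O$ have
$\alpha(O)=\infty$. By \eqref{core:pairs}, the distance between two distinct
points of $Z\cap K$ is bounded below. So $Z$ is locally finite in $D$.

Fix $x\in D\setminus Z$, and let $K\subset D$ be a closed disc centered at
$x$. By the Riesz representation theorem, on an open neighborhood $V\subset K$
of $x$ we have $\mu=\phi\,\sigma$ with $\phi\in L^2(V,\sigma)$. The measure
$\omega=|\phi|^2\sigma$ satisfies
\[
 \alpha(O)^2=\omega(O)\qquad\text{for every open }O\subset V .
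\]
An atom of $\omega$ would be an atom of $\mu$, so $\omega$ has none. After
shrinking $V$, we may therefore assume $\omega(V)\leq C_K^{-2}$. For pairs of
discs contained in $V$, inequality \eqref{core:pairs} becomes
\begin{equation}\label{core:product}
 \omega\bigl(B_{d/20}(p)\bigr)\,\omega\bigl(B_{d/20}(p')\bigr)
 \leq(16\pi)^2d^4 .
\end{equation}

Let $Q$ be a small square near $x$, of side $\ell$. Any two distinct points of
$Q$ lie in two dyadic subsquares $Q_1$, $Q_2$ of a common side $2^{-k}\ell$
whose centers are at a distance between $20\cdot2^{-k}\ell$ and
$50\cdot2^{-k}\ell$. To see this, take the first generation for which the
lower bound holds. For each $k$ there are at most $C4^k$ such pairs of
squares. By \eqref{core:product}, each pair satisfies
$\omega(Q_1)\omega(Q_2)\leq C16^{-k}\ell^4$. Since $\omega$ has no atoms, the
diagonal is null for $\omega\otimes\omega$. Hence
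\[
 \omega(Q)^2\leq C\sum_{k\geq0}4^k16^{-k}\ell^4\leq C_0^2\ell^4,
\]
with an absolute constant $C_0$. Thus $\omega\leq C_0\dd x$ near $x$.

Write $\sigma=\sigma_1\dd x+\sigma_2$, with $\sigma_2$ singular. Near $x$ it
follows that $\phi=0$ almost everywhere with respect to $\sigma_2$, and that
$\mu$ is the function $\phi\sigma_1$. Moreover,
\[
 \mu^2=(|\phi|^2\sigma_1)\,\sigma_1\leq C_0\sigma_1 .
\]
So $\mu$ is square integrable near $x$, and $\sigma$ is the pointwise product
$H\mu$ there. The last inequality now reads $\mu^2\leq C_0H\mu$, which gives
\begin{equation}\label{core:density}
 |\mu|\leq C_0|H| .
\end{equation}

We have shown that, on $D\setminus Z$, the distribution $\mu$ is a function
satisfying \eqref{core:density}. The difference between $\mu$ and this
function belongs to $H^{-1}(D)$ and is supported in $Z$, so it vanishes. As
$H\in L^p$ for all $p<\infty$, elliptic regularity gives
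$H\in W^{2,p}_\loc(D)$. Hence $H$ and $\mu$ are locally bounded in $D$.

\subsubsection*{Oscillating fields and the limiting equation}
We next prove that $\kappa=0$. We now know that $\gamma\in W^{1,2}_\loc(D)$,
and so
\[
 n_X=4\,\dbar(X\gamma)+X\mu,\qquad Sn_X=4\,\partial(X\gamma)+S(X\mu).
\]
Consider fields $X$ with support in a fixed compact subset of $D$, with
$\|DX\|_\infty$ bounded and $\|X\|_\infty\to0$. Then
\[
 n_X-4b\gamma\to0,\qquad Sn_X-4a\gamma\to0\qquad\text{in }L^2 .
\]
Consequently $\mathcal C_0(X)\to0$. Since $\mu$ and $H$ are locally bounded,
\eqref{core:hermitian} and \eqref{core:exterior} give $\mathcal P(X)\to0$.
By \eqref{core:schwarz} with $Y=X$ and \eqref{core:complex},
\begin{equation}\label{core:defect}
 \int b^2\dd\kappa'-\int ab\dd\kappa\to0 .
\end{equation}

Fix a real $\chi\in C_c^\infty(D)$ and a unit vector $\xi\in\C$. Apply
\eqref{core:defect}, as $t\to\infty$, to the two fields
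\[
 t^{-1}\chi(x)\cos(t\,\xi\cdot x),\qquad t^{-1}\chi(x)\sin(t\,\xi\cdot x).
\]
The sum of the two values of $ab$ tends uniformly to $\chi^2/4$. The sum of
the two values of $b^2$ tends uniformly to $\xi^2\chi^2/4$. Therefore
\[
 \xi^2\int\chi^2\dd\kappa'=\int\chi^2\dd\kappa .
\]
Adding these identities for $\xi=1$ and $\xi=i$ gives
$\int\chi^2\dd\kappa=0$. Since $\chi$ is arbitrary, $\kappa=0$.

Thus $(\partial H_\eps)^2\to(\partial H)^2$ in $\mathcal D'(D)$. The entries
of $\nabla g\otimes\nabla g-\frac12|\nabla g|^2I$ are multiples of the real
and imaginary parts of $(\partial g)^2$. We may therefore pass to the limit in
\eqref{red:first}. Since $H\in W^{2,p}_\loc(D)$, we obtain
\[
 0=\dv\Bigl(\nabla H\otimes\nabla H-\tfrac12(|\nabla H|^2+H^2)I\Bigr)
 =(\Delta H-H)\nabla H=-\mu\nabla H .
\]
This proves the proposition.
\end{proof}

\subsection{Identification of the limits}

\begin{proof}[Proof of Theorem~\ref{main:magnetic}]
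Let $D$ be a stable disc. By Proposition~\ref{core:local}, $\mu=0$ almost
everywhere on $D\cap\{\nabla H\neq0\}$. On $D\cap\{\nabla H=0\}$ the second
derivatives of $H$ vanish almost everywhere, so $\mu=H$ there. Thus
\eqref{intro:conclusion} holds in $D$.

By Lemma~\ref{red:index}, the distribution
$\mu-H\mathbf 1_{\{\nabla H=0\}}$ is supported in a finite set. It belongs to
$H^{-1}(\Omega)$, so it vanishes. Hence
\[
 -\Delta H+\mathbf 1_{\{\nabla H\neq0\}}H=0\quad\text{in }\Omega,
 \qquad H-1\in W^{1,2}_0(\Omega).
\]
Testing with $H^-$ and with $(H-1)^+$ gives $0\leq H\leq1$. Harnack's
inequality gives $H>0$, and elliptic regularity gives
$H\in W^{2,p}_\loc(\Omega)$ for all $p<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:nonmagnetic}]
The current $j_\eps=\im(\bar u_\eps\nabla u_\eps)$ is divergence-free, and
$\|j_\eps\|_2\leq CN_\eps$. Write $j_\eps=-N_\eps\Rot\nabla H_\eps$, where
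$H_\eps$ has mean zero. Along a subsequence, $H_\eps\rightharpoonup H$ in
$W^{1,2}(\Omega)$. We must show that $\mu=-\Delta H$ vanishes.

Lemmas~\ref{red:index} and~\ref{red:negligible} hold with the same proofs,
with $A=0$, $h=0$ and $N_\eps$ in place of $\hex$. In a stable disc $D$ we use
the variations
\[
 u_t\circ\Phi_t=e^{-it\psi}u,\qquad\psi\in C_c^\infty(D).
\]
The computation in Lemma~\ref{core:second} applies with $B=\nabla\psi$, and
there is no magnetic term. So the second line of \eqref{core:london} is
absent, and so is the correction $iHX$ in \eqref{core:normalized}.

The proof of Lemma~\ref{core:domination} then gives \eqref{core:schwarz} with
\[
 n_X=4\gamma\,\dbar X,\qquad\mathcal P=\beta,
\]
and with the term $2X^2\gamma^2$ omitted from $\mathcal C_0$. Formulas
\eqref{core:exterior} and \eqref{core:offdiagonal} hold for $\mu=-\Delta H$.
Hence \eqref{core:pairs} holds with $\sigma=0$.

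In this case $\alpha(O)=\infty$ for every open set $O$ meeting $\supp\mu$.
By \eqref{core:pairs}, $\supp\mu$ is locally finite in $D$, and therefore
$\mu=0$ in $D$. Lemma~\ref{red:index} now shows that $\mu$ is supported in a
finite set, so $\mu=0$ in $\Omega$. Since the argument applies to every
subsequence, the whole sequence converges.
\end{proof}

\begin{thebibliography}{BCLR13}

\bibitem[AIM09]{AIM09}
K.~Astala, T.~Iwaniec and G.~Martin,
\emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in
the Plane}, Princeton University Press, 2009.

\bibitem[Ayd08]{Ayd08}
H.~Aydi, Lines of vortices for solutions of the Ginzburg--Landau equations,
\emph{J. Math. Pures Appl.} 89 (2008).

\bibitem[BCLR13]{BCLR13}
D.~Balagu\'e, J.~A. Carrillo, T.~Laurent and G.~Raoul,
Dimensionality of local minimizers of the interaction energy,
\emph{Arch. Ration. Mech. Anal.} 209 (2013).

\bibitem[CS02]{CS02}
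L.~Caffarelli and J.~Salazar, Solutions of fully nonlinear elliptic equations
with patches of zero gradient: existence, regularity and convexity of level
curves, \emph{Trans. Amer. Math. Soc.} 354 (2002).

\bibitem[CSS04]{CSS04}
L.~Caffarelli, J.~Salazar and H.~Shahgholian, Free-boundary regularity for a
problem arising in superconductivity,
\emph{Arch. Ration. Mech. Anal.} 171 (2004).

\bibitem[CDM16]{CDM16}
J.~A. Carrillo, M.~G. Delgadino and A.~Mellet, Regularity of local minimizers
of the interaction energy via obstacle problems,
\emph{Comm. Math. Phys.} 343 (2016).

\bibitem[CRS96]{CRS96}
S.~J. Chapman, J.~Rubinstein and M.~Schatzman, A mean-field model of
superconducting vortices, \emph{European J. Appl. Math.} 7 (1996).

\bibitem[CJ22]{CJ22}
A.~Contreras and R.~L. Jerrard, Local minimizers with unbounded vorticity for
the 2D Ginzburg--Landau functional,
\emph{Comm. Pure Appl. Math.} 75 (2022).

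\bibitem[CSe12]{CSe12}
A.~Contreras and S.~Serfaty, Large vorticity stable solutions to the
Ginzburg--Landau equations, \emph{Indiana Univ. Math. J.} 61 (2012).

\bibitem[Dea26]{Dea26}
F.~Deangelis, Solution of the Mumford--Shah conjecture, preprint (2026),
arXiv:2609.26732.

\bibitem[IO22]{IO22}
T.~Iwaniec and J.~Onninen, The Dirichlet principle for inner variations,
\emph{Math. Ann.} 383 (2022).

\bibitem[Le09]{Le09}
N.~Q. Le, Regularity and nonexistence results for some free-interface problems
related to Ginzburg--Landau vortices,
\emph{Interfaces Free Bound.} 11 (2009).

\bibitem[Rod19]{Rod19}
R.~Rodiac, Description of limiting vorticities for the magnetic 2D
Ginzburg--Landau equations,
\emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 36 (2019).

\bibitem[Rod23]{Rod23}
R.~Rodiac, Stability conditions for mean-field limiting vorticities of the
Ginzburg--Landau equations in 2D, arXiv preprint (2023).

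\bibitem[SS00]{SS00}
E.~Sandier and S.~Serfaty, A rigorous derivation of a free-boundary problem
arising in superconductivity,
\emph{Ann. Sci. \'Ecole Norm. Sup.} 33 (2000).

\bibitem[SS03]{SS03}
E.~Sandier and S.~Serfaty, Limiting vorticities for the Ginzburg--Landau
equations, \emph{Duke Math. J.} 117 (2003).

\bibitem[SS07]{SS07}
E.~Sandier and S.~Serfaty,
\emph{Vortices in the Magnetic Ginzburg--Landau Model},
Progress in Nonlinear Differential Equations and Their Applications 70,
Birkh\"auser, 2007.

\bibitem[Ser05]{Ser05}
S.~Serfaty, Stability in 2D Ginzburg--Landau passes to the limit,
\emph{Indiana Univ. Math. J.} 54 (2005).

\end{thebibliography}

\end{document}
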